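# The spectra of elliptic operators with spectral cuts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which sequences of complex numbers are spectra of classical elliptic pseudodifferential operators of order $m$ with given spectral cuts, on a closed manifold of dimension $n\ge2$. The known necessary conditions turn out to be sufficient. They are Weyl's upper bound, the resolvent trace expansion in each sector between two cuts, the vanishing of the residue of the sectorial projections, and the nonvanishing of the leading coefficient in narrow sectors. All eigenvalues are prescribed exactly, with algebraic multiplicities. The manifold is arbitrary, and for one cut the operator can be taken scalar. For even $m$, the same sequences are also spectra of realizations $(P+G)_T$ in the Boutet de Monvel calculus on any compact manifold with boundary.

## 1. Introduction

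The aim of this paper is to prove a converse to the theorems of Seeley and Wodzicki on zeta functions of elliptic operators. We begin by recalling what these theorems say about the eigenvalues.

Let $P$ be a classical pseudodifferential operator ($\psi$do) of integer order $m>0$ in a vector bundle over a closed $n$-dimensional manifold $X$. We say that $P$ has a *spectral cut* at the angle $\theta$ if its principal symbol has no eigenvalues on $e^{i\theta}[0,\infty[\,$. The spectrum is then a sequence $\Lambda$ without finite accumulation points. Sequences are unordered and may be finite or empty, and eigenvalues are repeated according to algebraic multiplicity. Set
$$
\rho=n/m,\qquad N=\lfloor\rho\rfloor+1,\qquad R_\Lambda(\lambda)=\sum_{\mu\in\Lambda}(\mu-\lambda)^{-N}.\tag{1.1}
$$
There are $O(r^\rho)$ eigenvalues of modulus $\le r$. By Seeley [S1], the zeta function $\sum\mu^{-s}$ extends meromorphically, with at most simple poles at the points $(n-j)/m$, and is regular at $0$. The corresponding statement for the resolvent (Grubb and Seeley [GS]) is
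$$
R_\Lambda(te^{i\theta})\sim\sum_{j\ge0}c_j\,t^{(n-j)/m-N}+\sum_{k\ge1}c'_k\,t^{-k-N}\log t,\qquad t\to+\infty.\tag{1.2}
$$

When there are two cuts $\theta<\varphi$, the eigenvalues between them are singled out by the sectorial projection
$$
\Pi_{\theta,\varphi}(P)=\tfrac i{2\pi}(\log_\theta P-\log_\varphi P),\tag{1.3}
$$
cf. Ponge [P], Grubb [G2]. Their contribution to (1.2) could a priori contain a term $t^{-N}\log t$, proportional to $\operatorname{res}\Pi_{\theta,\varphi}(P)$. Wodzicki [W] proved that this residue is zero.

Gaarde and Grubb [GG] constructed logarithms and sectorial projections for realizations $B=(P+G)_T$ of elliptic boundary problems. In both settings the range of the projection is in general only known to contain the generalized eigenspaces for the sector. It is natural to ask which eigenvalues a sector can hold, and whether there are further relations of Wodzicki's kind between different sectors.

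We answer both questions for closed manifolds. Theorem 2.1 states that *the growth bound and the validity of* (1.2) *in each sector characterize the spectrum*, provided that $c_0\ne0$ in the occupied sectors of opening $\le\pi m/n$. Thus there are no further relations, and the class of spectra depends on $X$ only through its dimension.

Section 2 contains the precise statement and its reduction to one sector. In Section 3 we construct a comparison spectrum $M$ with the same local invariants as $\Lambda$, such that the quotient $F$ of the canonical products of $\Lambda$ and $M$ is of minimal type away from its poles. The main step is Section 4. There we find an elliptic operator $P_0$ with spectrum $M$, a smooth function $b$ and a functional $f$ with smooth density, such that
$$
F(\lambda)=1+f\big((P_0-\lambda)^{-1}b\big).\tag{1.4}
$$
Then $P_0+bf(\cdot)$ has spectrum $\Lambda$. The difficulty is that $b$ and $f$ must be smooth, while the residues of $F$ are only bounded by $\exp(o(|\lambda|^\rho))$. We overcome it with long Jordan-type chains in $P_0$. Section 5 gives consequences and examples.

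Among earlier works, Agmon [A] proved completeness of the root vectors when all sectors have opening $<\pi m/n$. Agranovich and Markus [AM] showed that the counting function has exact order $r^\rho$ when $c_0\neq0$, and gave examples of unusual spectral behavior. Seeley [S3] showed that the spectrum can be empty in the absence of a cut. The effect of small random perturbations is described in Sjöstrand [Sj], and Colin de Verdière [C2] prescribed finitely many eigenvalues of a Laplacian.

Closest in method are the works of Baranov and Yakubovich [BY] and Hansmann [Ha], where spectra of abstract operators are removed or prescribed through rank one determinants. Ellipticity and smoothness play no role there. Section 4 borrows the idea of pole assignment in companion form from control theory, and Lemma 3.2 uses ideas from the theory of the indicator of an entire function [L].

## 2. The conditions on the spectrum

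Fix integers $n\ge2$, $m\ge1$ and angles $\theta_1<\dots<\theta_{i_0}<\theta_{i_0+1}=\theta_1+2\pi$, where $i_0\ge1$. Let $S_i$ be the open sector $\theta_i<\arg\lambda<\theta_{i+1}$.

**Theorem 2.1.** *Let $X$ be any closed $n$-dimensional manifold. A sequence $\Lambda$ is the spectrum of a classical $\psi$do of order $m$ in some nonzero vector bundle over $X$, with spectral cuts at all the $\theta_i$, if and only if the following hold.*

(a) *$\Lambda$ has $O(r^\rho)$ points of modulus $\le r$ as $r\to\infty$, and all but finitely many of its points lie in closed subsectors of the $S_i$.*

(b) *For each $i$, the sequence $\Lambda_i=\Lambda\cap S_i$ has an expansion* (1.2) *with $\theta=\theta_i$.*

(c) *Call $S_i$ active if its opening is $>\pi m/n$ or the coefficient $c_0$ of $\Lambda_i$ is nonzero. Then at least one sector is active, and $\Lambda_i$ is finite for the others.*

*The bundle can be taken trivial, of rank equal to the number of active sectors.*

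*Proof of necessity.* Nearby rays are also cuts, and the resolvent exists for large $\lambda$ in a sector around each cut [S1]. It maps into $H^m$, so its singular values are $O(j^{-1/\rho})$. The same bound holds for its eigenvalues by Weyl's inequalities [GK]. This gives (a).

Adding or removing finitely many points affects neither the form of (1.2) nor $c_0$. Let $\Pi_i$ be the sectorial projection for $S_i$, with the cuts rotated slightly if they meet eigenvalues. (For one cut, take the identity.) It is a classical $\psi$do of order $0$, whose principal symbol is the spectral projection for $S_i$ of the principal symbol of $P$ [P], [G2]. By Lidskii's theorem, $\operatorname{Tr}(\Pi_i(P-\lambda)^{-N})$ equals $R_{\Lambda_i}(\lambda)$ up to finitely many terms. By [GS, Th. 2.7], this trace has an expansion (1.2) with an additional term $t^{-N}\log t$, whose coefficient is a multiple of $\operatorname{res}\Pi_i$. The residue vanishes by [W], so (b) holds.

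The coefficient $c_0$ is a nonzero constant times the integral over the cosphere bundle of $\sum e^{-\rho}$, summed over the eigenvalues $e\in S_i$ of the principal symbol. If such eigenvalues exist and the opening is $\le\pi/\rho$, all terms lie in one open half-plane, so $c_0\ne0$. If none exist, $\Pi_i$ is a compact projection and $\Lambda_i$ is finite. This gives (c). $\square$

Note that the choice of ray in (b) is immaterial. In a closed sector that avoids a conic neighborhood of $\Lambda_i$, the remainders in (1.2) extend holomorphically and are bounded for large $|\lambda|$. If a remainder is $O(|\lambda|^{-k})$ on one interior ray, the three lines theorem shows that it is $O(|\lambda|^{-ck})$ in any smaller sector, with $c>0$ independent of $k$. So the full expansion holds uniformly there.

By rotation and direct sums, sufficiency therefore follows from the next theorem. The finitely many points outside the active sectors are assigned to any one summand.

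**Theorem 2.2.** *Let $S=\{\lambda\neq0\mid|\arg\lambda|<\beta\}$, where $0<\beta\le\pi$. Let $\Lambda$ have $O(r^\rho)$ points of modulus $\le r$, with all but finitely many in a sector $|\arg\lambda|\le\omega_0<\beta$. Assume that* (1.2) *holds with $\theta=\pi$, and that $c_0\ne0$ if $2\beta\rho\le\pi$.*

(i) *On any closed $n$-dimensional manifold there is a scalar classical $\psi$do of order $m$, with principal symbol taking values in $S$, whose spectrum is $\Lambda$.*

(ii) *Let $m$ be even, and let $X$ be a compact $n$-dimensional manifold with boundary, with a metric of product type near the boundary. Then $\Lambda$ is the spectrum of a scalar realization $(P+G)_T$ of order $m$ which is parameter-elliptic, in the sense of* [G1]*, on all rays outside $S$. Here $P$ is a positive multiple of $(1-\Delta)^{m/2}$ plus a $\psi$do with kernel supported in the interior, $G$ has a $C^\infty$ kernel, and $Tu=\{\Delta^ju|_{\partial X}\}_{0\le j<m/2}$.*

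The two cases are proved together in Sections 3 and 4.

## 3. A comparison spectrum

For the moment, replace by $1$ the finitely many points of $\Lambda$ that are zero or lie outside $|\arg\lambda|\le\omega_0$. With $\zeta_\Lambda(s)=\sum\mu^{-s}$ we have
$$
\int_0^\infty t^{N-1-s}R_\Lambda(-t)\,dt=\frac{\Gamma(s)\Gamma(N-s)}{\Gamma(N)}\,\zeta_\Lambda(s),\qquad\rho<\operatorname{Re}s<N.\tag{3.1}
$$
By (1.2), $\zeta_\Lambda(s)/s$ has at most simple poles, located at the points $(n-j)/m$. Denote the residues by $I_j(\Lambda)$. Put $a=I_0(\Lambda)$; it is a positive multiple of $c_0$.

Suppose that $M$ is another such sequence, with the same $I_j$ for all $j$. Then $\Gamma(s)(\zeta_\Lambda-\zeta_M)(s)$ has only simple poles at the negative integers. Hence
$$
R_\Lambda(\lambda)-R_M(\lambda)\sim\sum_{k\ge1}c''_k\lambda^{-N-k}.\tag{3.2}
$$

We obtain $M$ by modifying the spectrum of a model operator. Let
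$$
\mathcal C=\{\xi\in\mathbb R^n\mid\xi_n>0,\ \tfrac18<\xi_j/\xi_n<\tfrac38\text{ for }j<n\}.
$$
The next two lemmas are proved in the Appendix.

**Lemma 3.1.** *There is a selfadjoint scalar operator $L$ of order $m$ with positive principal symbol, which is a classical $\psi$do in case* (i)*, and a realization as described in* (ii) *with $G=0$ in case* (ii)*, with the following properties.*

(1) *$L$ has an orthonormal eigenbasis containing vectors $u_k$, indexed by all large $k\in\mathcal C\cap\mathbb Z^n$, with $Lu_k=k_n^mu_k$.*

(2) *Let $q(\xi)$ be a classical symbol supported in a closed subcone of $\mathcal C$, and let $l\in\mathbb Z^n$. The operator sending $u_k$ to $q(k)u_{k+l}$ for large $k$, and the other basis vectors to $0$, is a classical $\psi$do with kernel supported in the interior. In homogeneous canonical coordinates $(x,\xi)\in\mathbb T^n\times\mathcal C$ on an open cone in $T^*X$, its principal symbol is that of $e^{il\cdot x}q(\xi)$, and it vanishes outside this cone. In these coordinates $L$ has principal symbol $\xi_n^m$.*

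(3) *The spectrum of $L$ satisfies* (1.2)*, its counting function is asymptotic to a constant times $r^\rho$, and for large $r$,*
$$
\#\{\mu\mid\big||\mu|-r\big|\le s\}\le C(sr^{\rho-1}+r^{\rho-1/m}),\qquad0\le s\le r.\tag{3.3}
$$

Vectors and matrices whose entries in this basis decrease rapidly are $C^\infty$ functions and operators with $C^\infty$ kernel, respectively.

Let $E(u)=(1-u)\exp(\sum_{j=1}^{N-1}u^j/j)$ be the Weierstrass factor, and put $e(v,w)=\log|E(\frac{v+1}{w+1})|$. For a measure $\nu$ with compact support in $\,]-\pi,\pi[\,$, call $\int e^{-i\rho\theta}d\nu(\theta)$ its *moment*. Define
$$
U_{\Lambda,r}(v)=r^{-\rho}\sum_{\mu\in\Lambda}e(v,\mu/r),\qquad U_\nu(v)=\int\!\!\int_0^\infty e(v,te^{i\theta})\,d(t^\rho)\,d\nu(\theta).
$$

**Lemma 3.2.** *There are $\omega\in\,]\omega_0,\beta[\,$, angles $\varphi_1,\dots,\varphi_l\in[-\omega,\omega]$ and $\delta>0$ with the following property. For every positive measure $\tau$ on $[-\omega,\omega]$ of mass $\le\delta$ there are $a_i\ge0$ such that $\nu=\tau+\sum a_i\delta_{\varphi_i}$ has moment $a$, and*
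$$
U_{\Lambda,r}(v)\le U_\nu(v)+o(1)\quad\text{as }r\to\infty,\text{ uniformly for }|v|=1.\tag{3.4}
$$

Choose $K$ so large that the counting function of $K^mL$ is asymptotically at most $\delta r^\rho$. Choose disjoint closed subcones $\mathcal C_0,\dots,\mathcal C_{l+1}$ of $\mathcal C$ with nonempty interior, where $\mathcal C_0$ is given by $\xi_j/\xi_n\in\overline I$ $(j<n)$ for an open interval $I$. The cone $\mathcal C_0$ is reserved for Section 4. Choose smooth homogeneous functions as follows:

- $\psi_i\ge0$ of degree $-n$, supported in $\mathcal C_i$, with $\int_{|\xi|=1}\psi_i=n$, for $1\le i\le l$;
- $\vartheta$ of degree $0$, with values in $[-\omega,\omega]$, supported in $\mathcal C_1\cup\dots\cup\mathcal C_l$ and equal to $\varphi_i$ on $\operatorname{supp}\psi_i$;
- $\psi\ge0$ of degree $0$, not identically zero, supported in $\mathcal C_{l+1}$.

Let $p$ be a symbol on $\mathcal C$ which equals $(K\xi_n)^m$ outside $\mathcal C_1\cup\dots\cup\mathcal C_{l+1}$ and satisfies
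$$
p(\xi)\sim e^{i\vartheta}\Big((K\xi_n)^{-n}+\sum_ia_i\psi_i\Big)^{-1/\rho}+\sum_{j\ge1}d_j\,\psi\,\xi_n^{m-j}.\tag{3.5}
$$
Assign to $u_k$ the number $p(k)$, and to every other basis vector its eigenvalue for $K^mL$. Let $M$ be the resulting sequence. Fix $\alpha,\gamma$ with $\omega<\alpha<2\gamma<\beta$. After changing finitely many numbers, $M$ lies in $\{\lambda\ne0\mid|\arg\lambda|<\alpha\}$.

The sequence $M$ satisfies (1.2). Indeed, up to finitely many terms, $R_M$ differs from the corresponding sum for $K^mL$ by the difference of the traces for two elliptic Fourier multipliers on $\mathbb T^n$. Counting lattice points shows that $M$ satisfies (3.3), and that
$$
r^{-\rho}\sum_{\mu\in M}\delta_{\mu/r}\to d(t^\rho)\,d\nu(\theta)\quad\text{vaguely},\qquad\nu=\tau+\sum a_i\delta_{\varphi_i}.\tag{3.6}
$$
Here $\tau$ has mass $\le\delta$ and does not depend on the $a_i$ or $d_j$. We choose the $a_i$ by Lemma 3.2. Then $I_0(M)=a$.

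Next we choose the $d_j$. By Poisson summation, $\sum_k(p(k)^{-s}-(Kk_n)^{-ms})$ differs from the corresponding integral by an entire function vanishing at $s=0$. For $j\ge1$, the term of degree $-ms-j$ in $p^{-s}$ is $-s\,d_j\psi K^{-ms-m}\xi_n^{-ms-j}$ plus $s$ times an expression involving only $d_1,\dots,d_{j-1}$. Integration in polar coordinates shows that $I_j(M)$ is a nonzero multiple of $d_j$ plus a function of $d_1,\dots,d_{j-1}$. We can thus arrange successively that $I_j(M)=I_j(\Lambda)$, and (3.2) holds.

Finally we separate the points. Number them by increasing modulus and put $\varepsilon_j=c\exp(-j^{1/(2n)})$ with $c$ small. Move the $j$th point by at most $2j\varepsilon_j$, so that its distance from its predecessors is at least $\varepsilon_j$. These displacements decrease rapidly, so (3.2), (3.3) and (3.6) are preserved. The points are now distinct, and those of modulus comparable to $r$ satisfy
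$$
|\mu-\mu'|\ge\exp(-Cr^{1/(2m)}).\tag{3.7}
$$
Integrate (3.3) against $ds/s$ from half this gap up to $\varepsilon r$. For fixed $\varepsilon\in\,]0,1[\,$ we get, uniformly for $|\lambda|=r\to\infty$,
$$
{\sum_{\mu\in M}}'\log^+\frac{\varepsilon r}{|\mu-\lambda|}\le(C\varepsilon+o(1))\,r^\rho,\tag{3.8}
$$
where the prime means that a point nearest to $\lambda$ is omitted.

**Proposition 3.3.** *There is a meromorphic function $F$ whose order at each point is the multiplicity in the original sequence $\Lambda$ minus the multiplicity in $M$, such that as $\lambda\to\infty$,*
$$
F(\lambda)\sim1+\sum_{k\ge1}F_k\lambda^{-k}\quad\text{for }|\arg\lambda|\ge2\gamma,\tag{3.9}
$$
$$
|F(\lambda)|\le\exp(o(|\lambda|^\rho))\max\{1,|\lambda|/\operatorname{dist}(\lambda,M)\}\quad\text{in all directions}.\tag{3.10}
$$

*Proof.* It suffices to treat the modified sequence, since the exceptional points $\mu$ are restored by factors $(\mu-\lambda)/(1-\lambda)$. The quotient $F$ of the canonical products of genus $N-1$ satisfies $(\log F)^{(N)}=-(N-1)!\,(R_\Lambda-R_M)$. By (3.2), we obtain (3.9) after multiplying by the exponential of a polynomial of degree $<N$. Taylor's formula for $\log F$ at $-r$ then gives
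$$
\log|F(rv)|=r^\rho\big(U_{\Lambda,r}(v)-U_{M,r}(v)\big)+O(1),\qquad|v|=1.
$$
For $|\arg w|\le\alpha$, the kernel $e(v,w)+\log^+(\varepsilon/|w-v|)$ is continuous, is $O(|w|^{-N})$ at infinity, and is $\ge e(v,w)$. Apply (3.6) to it, and use (3.8). This gives, uniformly for $|v|=1$,
$$
U_{M,r}(v)\ge U_\nu(v)-C\varepsilon-o(1)-r^{-\rho}\log^+\frac r{\operatorname{dist}(rv,M)}.
$$
Since $\varepsilon$ is arbitrary, (3.10) follows from (3.4). $\square$

## 4. Realization of the determinant

**Proposition 4.1.** *There is an operator $P_0$ of the type required in Theorem* 2.2*, with spectrum $M$, and there are a vector $b$ and a linear functional $f$ with rapidly decreasing coefficients, such that* (1.4) *holds.*

*Proof.* We construct $P_0$ as the square of a matrix $Q$. If $\mu\in M$ is assigned to a basis vector, the corresponding diagonal entry of $Q$ will be $\sqrt\mu$. We call this number the *node* of the vector. All nodes lie inside the sector $V=\{|\arg z|\le\gamma\}$, and $\gamma<\pi/2$.

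*Step 1. A contour integral.* By the Borel–Ritt theorem there is a function $H$, holomorphic near the closed sector $|\arg\lambda|\le2\gamma$, with $H\sim\sum_{k\geq1}F_k\lambda^{-k}$ there. Put $\Phi(z)=-2z(F-1-H)(z^2)$. Apply Cauchy's formula to $F-1$ outside this sector and to $H$ inside it. For $\lambda<0$ we get
$$
F(\lambda)-1=\frac1{2\pi i}\int_{\partial V}\Phi(z)g(z)\,dz,\qquad g(z)=(z^2-\lambda)^{-1}.\tag{4.1}
$$
The function $\Phi$ decreases rapidly on $\partial V$. In $V$ it has at most simple poles, at the nodes.

Choose constants
$$
\sin\gamma<\kappa_0<\kappa_1<\kappa_2<\kappa<\sin(\beta/2),
$$
and choose $\eta\in\,]0,\kappa_0[\,$ so small that $\kappa_1+\eta<\kappa_2$ and $\sigma=(\kappa_0+\eta)/(\kappa_1-\eta)<1$.

Put $[z]=|z|^2/\operatorname{Re}z$. On the arc $\{z\in V\mid[z]=r\}$ one has $|z-r|\le r\sin\gamma$. Let $q>1$, take $r_J\in[q^J,q^J+1]$, and define $h_J$ by $r_J=(Kh_J)^{m/2}$. We write $h$ for $h_J$ when $J$ is understood. There are $O(h^n)$ nodes of modulus $O(r_J)$, so $r_J$ can be chosen with the arc $[z]=r_J$ at distance $\ge ch^{-n}$ from all nodes. Let
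$$
\Omega_J=\{z\in V\mid r_J\le[z]\le r_{J+1}\},\qquad D_J(t)=\{|z-r_J|\le tr_J\}.
$$
For $q$ close to $1$ and $J\ge J_0$, with $J_0$ large, we have $\Omega_J\subset D_J(\kappa_0)$, $[r_J,r_{J+2}]\subset D_J(\eta/2)$ and $h_{J+1}\le2h_J$.

For a general holomorphic $g$, let $A_J(g)$ be the part of the integral (4.1) over the two straight sides of $\Omega_J$. Let $C_J(g)$ be the integral of the same expression over the arc $[z]=r_J$, directed upwards. The measure defining $A_J$ has mass $O(h^{-\infty})$. By (3.10), the measure defining $C_J$ has mass $\le\exp(o(h^n))$, and
$$
(A_J+C_{J+1}-C_J)(g)=\sum_{y\in\Omega_J}g(y)\operatorname*{Res}_y\Phi,\qquad|\operatorname*{Res}_y\Phi|\le\exp(o(h^n)).\tag{4.2}
$$
We write $\|\cdot\|_J$ for the norm of a functional with respect to $\sup_{D_J(\kappa_1)}|g|$.

*Step 2. Interpolation.* For distinct points $x_1,\dots,x_d$, let $\pi_i(z)=\prod_{j\le i}(z-x_j)$, with $\pi_0=1$. Newton's formula for the interpolation polynomial $\mathcal Ig$ reads, in terms of divided differences,
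$$
\mathcal Ig=\sum_{i=1}^dg[x_1,\dots,x_i]\,\pi_{i-1},\qquad(g-\mathcal Ig)(y)=\pi_d(y)\,g[x_1,\dots,x_d,y].\tag{4.3}
$$
If all $x_i\in D_J(\eta)$, the Cauchy integral for the divided difference gives
$$
\sup_{D_J(\kappa_0)}|g-\mathcal Ig|\le C\sigma^d\sup_{D_J(\kappa_1)}|g|.\tag{4.4}
$$

Divided differences also describe functions of triangular matrices. Suppose that $Qe_i=x_ie_i+w_ie_{i+1}$ for $i<d$, and $Qe_d=x_de_d+\sum_yc_yv_y$, a finite sum with $Qv_y=yv_y$. Put $W_i=w_1\cdots w_i$, with $W_0=1$. Then
$$
g(Q)e_1=\sum_{i=1}^dW_{i-1}\,g[x_1,\dots,x_i]\,e_i+W_{d-1}\sum_yc_y\,g[x_1,\dots,x_d,y]\,v_y.\tag{4.5}
$$
This is checked directly for resolvents, and follows in general by Cauchy's formula.

The vectors $u_k$ with $k$ outside all the $\mathcal C_i$ provide at least $ch^n$ nodes in $\Omega_J\cap D_J(\eta)\cap D_{J-1}(\eta)$. Choose a set $Y_J$ of $o(h^n)$ of these nodes, so many that $\sigma^{\#Y_J}$ times the mass of $C_J$ is at most $\sigma^h$. Let $\widetilde C_J(g)=C_J(\mathcal Ig)$, with interpolation at $Y_J$. By (4.4),
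$$
\|C_J-\widetilde C_J\|_J+\|C_{J+1}-\widetilde C_{J+1}\|_J\le C\sigma^h.\tag{4.6}
$$
By Lagrange's formula, $\widetilde C_J$ is a combination of the values $g(y)$, $y\in Y_J$, with coefficients bounded by $\exp(o(h^n))$. Indeed, (3.8) gives for every small $\varepsilon$
$$
\sum_{y'\in Y_J\setminus\{y\}}\log\frac{2r_J}{|y-y'|}\le\#Y_J\log\frac2\varepsilon+(C\varepsilon+o(1))h^n.
$$

*Step 3. Strings and chains.* Choose $\chi_0\in C^\infty(\mathbb R,[0,1])$ which is positive exactly on $I$, equals $1$ on an interval of length $\ge|I|/2$, and is monotone on each side of that interval. We require $\varepsilon_0=\int_I|\log\chi_0|$ to be so small that
$$
3\varepsilon_0\le\tfrac14|I|\,|\log\sigma|,\qquad\kappa e^{-6\varepsilon_0/|I|}\ge\kappa_2.\tag{4.7}
$$
This is possible with $\chi_0$ vanishing like $\exp(-x^{-1/2})$ at the endpoints. Put $\chi(\xi)=\prod_{j<n}\chi_0(\xi_j/\xi_n)$.

Consider the $u_k$ with $k$ in the interior of $\mathcal C_0$ and node in some $\Omega_J$, $J\ge J_0$. Those with given $(k_2,\dots,k_n)$ form a *string*, ordered by $k_1$. The nodes of a string equal $(Kk_n)^{m/2}+O(k_n^{-\infty})$. They therefore lie in a single $\Omega_J$ and in $D_J(\eta)$, and $h\le k_n\le2h$. We define the entry of $Q$ leading from $u_k$ to the next vector of its string to be
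$$
w(k)=(Kk_n)^{m/2}\big(\kappa\chi(k)+e^{-\sqrt{k_n}}\big).\tag{4.8}
$$
All other basis vectors are regarded as strings of length one.

Call one of the strings in $\mathcal C_0$ *full* if $\chi_0(k_j/k_n)=1$ for $1<j<n$. In each $\Omega_J$, set one full string aside as the *auxiliary string*. Join the remaining full strings in any order, by entries $r_Je^{-\sqrt h}$ leading from the end of one to the beginning of the next. This gives the $J$th *chain*, of length at least $ch^n$. Strings not used in chains are called *free*, and so are their nodes. In particular, the auxiliary strings and the nodes in $Y_J$ are free.

The products of the entries along the $J$th chain satisfy
$$
W_i\ge\sigma^{|I|h/4}(\kappa_2r_J)^i\quad\text{for all }i.\tag{4.9}
$$
To see this, sum $\log^+(\kappa r_J/w)$ over the entries $w$ of one full string and the following joint. By the monotonicity of $\chi_0$, the sum is at most $k_n\varepsilon_0+2\sqrt{k_n}+\sqrt h\le3\varepsilon_0h$. The first $i$ entries involve at most $1+2i/(|I|h)$ strings, so (4.9) follows from (4.7).

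*Step 4. The free strings.* Let $e_1,\dots,e_d$ be the consecutive vectors of the $J$th auxiliary string on which $\chi=1$; here $d\ge|I|h/2-1$. Let $\delta_J=O(h^{-\infty})$ be a positive upper bound for the mass of $A_J$. With $\pi_i$, $W_i$ referring to these vectors, put
$$
b'_J=\delta_J^{1/2}e_1,\qquad f(e_i)=\delta_J^{-1/2}A_J(\pi_{i-1})/W_{i-1}.
$$
Since $\kappa_0+\eta<\kappa$, we have $|f(e_i)|\le\delta_J^{1/2}$. For the moment, let $f$ vanish on all other vectors of free strings. Then $f(g(Q)b'_J)=A_J(\mathcal Ig)$ by (4.3) and (4.5).

Each node $y$ of a free string has an eigenvector $v_y$ of $Q$ in the span of that string, with last coordinate $1$. Its coordinates satisfy $v_i=(y-x_{i+1})v_{i+1}/w_i$. A string in $\Omega_J$ has length $O(h)$, so (4.8) gives $\|v_y\|\le\exp(Ch^{3/2})$.

Now add a number of modulus $\exp(-h^{3/2})$ to the value of $f$ on the last vector of each free string in $\Omega_J$. If the string has length $d'$, at least one of $d'+1$ equally spaced arguments for this number gives $|f(v_y)|\ge\exp(-h^{3/2})/(d'+1)$ for all its nodes. On the finitely many vectors with node in $[z]<r_{J_0}$, put $f=1$. After rescaling the eigenvectors we have
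$$
f(v_y)=1\text{ for all free }y,\qquad\|v_y\|\le\exp(Ch^{3/2})\text{ for free }y\in\Omega_J.\tag{4.10}
$$
Here $h^{3/2}=o(h^n)$, since $n\ge2$.

Put $\widetilde A_J(g)=f(g(Q)b'_J)$, with the modified $f$. By (4.5), the modification contributes at most $C^h\exp(-h^{3/2})$ to the norm. So (4.4) gives
$$
\|A_J-\widetilde A_J\|_J\le C\sigma^{|I|h/2}.\tag{4.11}
$$
By (4.5) and (3.7), $\widetilde A_J$ is a combination of values at the nodes of the auxiliary string, with coefficients bounded by $\exp(Ch^{3/2})$.

*Step 5. The chains.* Define
$$
\ell_J=(A_J-\widetilde A_J)+(C_{J+1}-\widetilde C_{J+1})-(C_J-\widetilde C_J).\tag{4.12}
$$
By (4.6) and (4.11), $\|\ell_J\|_J\le C\sigma^{|I|h/2}$. By (4.2) and the descriptions of $\widetilde A_J$ and $\widetilde C_J$, we also have
$$
\ell_J(g)=\sum_ya_yg(y),\qquad|a_y|\le\exp(o(h^n)),
$$
where each $y$ is either a node of the $J$th chain or a free node in $D_J(\kappa_0)$.

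Let $e_1,\dots,e_d$ now be the $J$th chain, with nodes $x_i$ and associated $\pi_i$, $W_i$, $\mathcal I$. Put $s_J=\sigma^{|I|h/8}$. We complete the definition of $f$ and $Q$ by setting
$$
b''_J=s_Je_1,\qquad f(e_i)=\frac{\ell_J(\pi_{i-1})}{s_JW_{i-1}},\qquad Qe_d=x_de_d+\sum_{y\text{ free}}\frac{a_y\,\pi_d(y)}{s_JW_{d-1}}\,v_y.\tag{4.13}
$$
Since $|\pi_i|\le(\kappa_2r_J)^i$ on $D_J(\kappa_1)$, (4.9) gives $|f(e_i)|\le Cs_J$. By (4.9) and (4.10), the last sum in (4.13) has norm at most
$$
\exp(o(h^n))\Big(\frac{\kappa_0+\eta}{\kappa_2}\Big)^d\le Ce^{-c'h^n}.\tag{4.14}
$$
This is where the length of the chain compensates for the large residues. Since $g-\mathcal Ig$ vanishes at the nodes of the chain, (4.3) and (4.5) give
$$
f(g(Q)b''_J)=\ell_J(\mathcal Ig)+\sum_{y\text{ free}}a_y\,(g-\mathcal Ig)(y)=\ell_J(g).\tag{4.15}
$$

Let $A_*$ be the part of the integral (4.1) where $[z]\le r_{J_0}$. By the residue theorem, $A_*+C_{J_0}-\widetilde C_{J_0}$ is a finite sum $\sum a^*_yg(y)$ over free nodes. It therefore equals $f(g(Q)b_*)$ with $b_*=\sum a^*_yv_y$. We set
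$$
b=b_*+\sum_{J\ge J_0}(b'_J+b''_J).
$$
The coefficients of $b$ and $f$ decrease rapidly.

*Step 6. The operator.* Let $P_0$ be given by the matrix $Q^2$, with the domain of $L$. The following contribute rapidly decreasing matrices: the displacements made for (3.7), the last term in (4.8), the joints, and the sums in (4.13). Moreover, $\chi$ vanishes to infinite order on $\partial\mathcal C_0$, so it is $O(k_n^{-\infty})$ at the ends of the strings.

By Lemma 3.1(2), $P_0-K^mL$ is thus a classical $\psi$do with kernel supported in the interior, plus an operator with $C^\infty$ kernel. Over $\mathcal C_0$ the principal symbol of $P_0$ is
$$
(K\xi_n)^m(1+\kappa\chi(\xi)e^{ix_1})^2,
$$
whose argument is at most $2\arcsin\kappa<\beta$ in absolute value. Over the rest of $\mathcal C$ it is the leading term of (3.5), and elsewhere it is positive. So it takes values in $S$. In case (ii), the boundary model problem is that of $K^mL$, which is solved by odd reflection for all $\lambda\notin[0,\infty[\,$, and for $\lambda=0$ when the tangential covariable is nonzero. Hence $P_0$ is of the required type.

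Decompose $L_2(X)$ into the closed span of the chains and that of the free strings. Then $P_0$ is block triangular, and its off-diagonal block is smoothing by (4.14). The diagonal blocks therefore have compact resolvent. They are orthogonal sums of finite triangular matrices whose diagonal entries are the squares of the nodes. Thus the spectrum of $P_0$ is $M$.

Finally, take $g$ as in (4.1). Each of $b_*,b'_J,b''_J$ lies in a finite-dimensional $Q$-invariant subspace, on which $g(Q)=(P_0-\lambda)^{-1}$. By (4.15),
$$
f\big((P_0-\lambda)^{-1}b\big)=(A_*+C_{J_0}-\widetilde C_{J_0})(g)+\sum_{J\ge J_0}(\widetilde A_J+\ell_J)(g)=A_*(g)+\sum_{J\ge J_0}A_J(g).
$$
In the last step the terms $(C_J-\widetilde C_J)(g)$ telescope, and they tend to $0$ by (4.6). The right-hand side equals $F(\lambda)-1$ by (4.1). This proves (1.4) for $\lambda<0$, and hence everywhere by analytic continuation. $\square$

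*Proof of Theorem 2.2.* The operator $u\mapsto f(u)b$ has a $C^\infty$ kernel, so $P_0+bf(\cdot)$ is of the required type. Its perturbation determinant relative to $P_0$ is $F$. By the Weinstein–Aronszajn formula [K, Th. IV.6.2], its algebraic multiplicity at any point equals that of $P_0$ plus the order of $F$. By Proposition 3.3, this is the multiplicity in $\Lambda$. $\square$

This also completes the proof of Theorem 2.1.

## 5. Sectorial projections and boundary problems

The first consequence is that the parts of a spectrum in different sectors are independent of one another.

**Corollary 5.1.** *Let $P$ be a classical $\psi$do of order $m$ on a closed manifold of dimension $n\ge2$, with cuts $\theta<\varphi$, and let $\Pi_{\theta,\varphi}(P)$ have infinite rank. Then the eigenvalues between the cuts form the entire spectrum of a scalar elliptic $\psi$do of order $m$ on any closed $n$-dimensional manifold. Its principal symbol can be taken with values in that sector.*

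*Proof.* The sector is active by the proof of necessity, so Theorem 2.2 applies. $\square$

Theorem 2.2(ii) shows that for even $m$, every spectrum in Theorem 2.1 is also that of a boundary problem with the same cuts. In the other direction we have the following.

**Corollary 5.2.** *Let $B=P_T$ be the realization of a differential boundary problem of order $m$ in dimension $n\ge2$, parameter-elliptic on a ray in the sense of* [S2]*. On any closed $n$-dimensional manifold there is a scalar classical $\psi$do of order $m$ with that ray as a spectral cut and with the same spectrum as $B$.*

*Proof.* Condition (a) holds since $D(B)\subset H^m$. The expansion (1.2) holds, without logarithms, by [S2]. The coefficient $c_0$ is given by the same interior integral as in Section 2, so (c) holds. $\square$

**Example 5.3.** Let $\pi m/n<\varphi-\theta<2\pi$. Every finite sequence satisfies the hypotheses of Theorem 2.2 for this sector. Take the empty one. The resolvent of the resulting operator, or realization, is entire and is $O(|\lambda|^{-1})$ in the complementary sector. Hence $\Pi_{\varphi,\theta+2\pi}=0$ and $\Pi_{\theta,\varphi}$ is the identity, although there are no root vectors. So the inclusion of the root vectors in the range, in [GG, Prop. 4.1], can be as far from an equality as possible.

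**Example 5.4.** Let $m=n$, and define $\mu_j^\pm>1$ by $\mu_j^\pm\pm\log\mu_j^\pm=j$, for $j\ge2$. By the Euler–Maclaurin formula,
$$
\sum_j(\mu_j^\pm)^{-s}=\frac1{s-1}\pm\frac1s+\text{an entire function},
$$
with polynomial growth in vertical strips. Consider the real sequence $\Lambda=\{\mu_j^+\}\cup\{-\mu_j^-\}$. By inversion of (3.1), each half has an expansion (1.2) with an additional term $\pm\lambda^{-2}\log|\lambda|$, and these terms cancel in the sum. Thus $\Lambda$ is the spectrum of an operator with a cut at $\pi/2$, and of one with a cut at $-\pi/2$. It is not the spectrum of any operator of this order on a closed $n$-manifold having both cuts. Wodzicki's relation is the only obstruction.

**Example 5.5.** Let $m=n$, and let $\Lambda$ consist of the norms of the nonzero integral ideals of a number field. Its Dedekind zeta function has a single simple pole at $1$ and polynomial growth in vertical strips. So (1.2) holds with $c_0\ne0$. Hence every Dedekind zeta function equals $\operatorname{Tr}P^{-s}$ for a scalar elliptic $\psi$do $P$ of order $n$ on any closed manifold of dimension $n\ge2$. The principal symbol can be confined to an arbitrarily thin sector around $\mathbb R_+$.

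Our operators are pseudodifferential and nonselfadjoint, and the proof uses both features. We make no claim about differential or selfadjoint operators. For boundary problems with several cuts we have proved sufficiency only.

## Appendix A. Proofs of the two lemmas

*Proof of Lemma 3.1.* The construction is of the kind used for quasimodes on invariant tori [C1]. Embed $\mathbb T^{n-1}\times\,]-1,1[\,$ in a ball in the interior of $X$, with coordinates $(y_2,\dots,y_n,t)$ and dual variables $(\eta,\tau)$. For $\xi_n>0$ and $0<s=\xi_1/\xi_n<\frac12$, put
$$
t=\sqrt{2s}\sin x_1,\qquad\tau=\xi_n\sqrt{2s}\cos x_1,\qquad y_n=x_n-s\sin x_1\cos x_1,
$$
with $y_j=x_j$ for $1<j<n$ and $\eta_j=\xi_j$ for $j>1$. Then $\tau\,dt+\eta\,dy=\xi\,dx$, so this is a homogeneous canonical embedding into $T^*X\setminus0$.

By the calculus in [H2, Sect. 25.3], there is a classical Fourier integral operator $\mathcal F$ of order $0$ from $\mathbb T^n$ to $X$ associated with this embedding, such that $\mathcal F^*\mathcal F=1$ microlocally over a conic neighborhood $\mathcal C'$ of $\overline{\mathcal C}\setminus0$. (The Maslov line bundle is topologically trivial, so an elliptic symbol exists.) We take its kernel compactly supported in the interior. Choose cutoff symbols $\phi,\phi'$ with values in $[0,1]$, supported in $\mathcal C'$, such that for large $\xi$ we have $\phi=1$ near $\overline{\mathcal C}$ and $\phi'=1$ on $\operatorname{supp}\phi$. With $L_0=(1-\Delta)^{m/2}$ and $\Psi=\mathcal F\phi(D)\mathcal F^*$, put
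$$
L_1=\mathcal F\phi'(D)D_n^m\mathcal F^*+(1-\Psi)L_0(1-\Psi).
$$
This operator is symmetric with positive principal symbol, and $L_1\mathcal F=\mathcal FD_n^m$ microlocally near $\overline{\mathcal C}$.

Let $\Pi$ be the orthogonal projection onto the exponentials with $k\in\mathcal C$, $|k|\ge R$. Then $(\mathcal F^*\mathcal F-1)\Pi$ is smoothing, with small norm for large $R$. So $\mathcal F_0=\mathcal F\Pi(\Pi\mathcal F^*\mathcal F\Pi)^{-1/2}$ is an isometry on the range of $\Pi$, and differs from $\mathcal F\Pi$ by a smoothing operator. The operator $Z=L_1\mathcal F_0-\mathcal F_0D_n^m$ is smoothing, and $\mathcal F_0^*Z$ is symmetric. Hence
$$
L=L_1-Z\mathcal F_0^*-\mathcal F_0Z^*+\mathcal F_0(\mathcal F_0^*Z)\mathcal F_0^*
$$
is symmetric and satisfies $L\mathcal F_0=\mathcal F_0D_n^m$. Let the $u_k$ be the images under $\mathcal F_0$ of the normalized exponentials. This gives (1), and (2) follows from Egorov's theorem. For closed $X$, (3) follows from [GS] and from the Weyl law with remainder $O(r^{\rho-1/m})$ [H1].

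If $X$ has a boundary, we impose $Tu=0$. The kernel of $L-L_0$ is supported in $X_0\times X_0$, for a compact set $X_0$ in the interior. The realization is then the restriction to odd functions of a reflection-invariant selfadjoint scalar $\psi$do $\widetilde L$ on the double of $X$. This gives selfadjointness and (3.3).

Take a partition of unity $\phi_1+\phi_2=1$, with $\phi_1$ supported in the interior and equal to $1$ near $X_0$. Take $\phi'_j$ equal to $1$ near $\operatorname{supp}\phi_j$, with $\phi'_1$ supported in the interior and $\phi'_2=0$ near $X_0$. Then
$$
\phi'_1(\widetilde L-\lambda)^{-1}\phi_1+\phi'_2(L_{0,T}-\lambda)^{-1}\phi_2
$$
inverts $L_T-\lambda$ up to a smoothing error that is $O(|\lambda|^{-\infty})$ in a sector around $\mathbb R_-$. Indeed, the commutators with the $\phi'_j$ are supported where the operators are differential, and away from $\operatorname{supp}\phi_j$. Now (1.2) follows from [GS] for the first term, where $\operatorname{res}\phi_1=0$, and from [S2] for the second. The asymptotics of the counting function follow by the Hardy–Littlewood Tauberian theorem. $\square$

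*Proof of Lemma 3.2.* We use three facts.

First, $\log|E(u)|\le C|u|^{\rho'}$ for $\rho<\rho'\le N$. Hence
$$
U_{\Lambda,r}(v)\le C(1+|v|)^{\rho'},\qquad r\ge1.\tag{A.1}
$$
The function $U_\nu$ is continuous, and $|U_\nu|$ satisfies the same bound, since the logarithmic singularity is integrable along rays.

Secondly, for $|\arg v|>\omega_0$, $U_{\Lambda,r}$ is the real part of the holomorphic function that vanishes to order $N$ at $-1$ and has $N$th derivative $-(N-1)!\,r^{N-\rho}R_\Lambda(rv)$. So it converges locally uniformly there, to a limit depending only on $a$. The same calculation for $U_\nu$ identifies the limit. If $\nu$ has moment $a$ and support in $[-\omega_1,\omega_1]$, where $\omega_1>\omega_0$, then
$$
U_{\Lambda,r}\to U_\nu\quad\text{locally uniformly for }v\ne0,\ |\arg v|\ge\omega_1.\tag{A.2}
$$

Thirdly, for a real measure $\nu$ with moment zero,
$$
U_\nu(te^{i\theta})=2\pi t^\rho\int_{\varphi>\theta}\sin\rho(\varphi-\theta)\,d\nu(\varphi).\tag{A.3}
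$$
Indeed, both sides have the same Laplacian in $\mathbb C\setminus\{0\}$ and vanish near $\mathbb R_-$.

We shall find $\omega$ with $2\rho\omega\notin\pi\mathbb Z$, and positive, finitely supported measures $\nu_1,\nu_2$ on $[-\omega,\omega]$ with moment $a$, such that $\nu_2$ has positive mass at $\pm\omega$ and, for $v=e^{i\theta}$,
$$
U_{\Lambda,r}\le U_{\nu_1}+o(1),\qquad U_{\nu_2}-U_{\nu_1}\ge c\,(\omega-|\theta|)_+,\quad c>0.\tag{A.4}
$$
This suffices. Given $\tau$, add real masses of size $O(\delta)$ at $\pm\omega$ to obtain a measure $\tau'$ with moment zero. By (A.3), $U_{\tau'}(e^{i\theta})$ vanishes for $|\theta|\ge\omega$ and has Lipschitz constant $O(\delta)$. So $\nu=\nu_2+\tau'$ has the required properties when $\delta$ is small.

*The case $2\beta\rho>\pi$.* Take $\omega\in\,]\omega_0,\beta[\,$ with $2\rho\omega>\pi$ and $2\rho\omega\notin\pi\mathbb Z$. The numbers $e^{-i\rho\theta}$ with $|\theta|<\omega$ span $\mathbb C$ with positive coefficients. So there is a positive, finitely supported $\nu_0$ with moment $a$ and support in some $[-\omega_1,\omega_1]$, where $\omega_0<\omega_1<\omega$.

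Write $\,]-\omega,\omega[\,$ as a finite union of open intervals of length $\pi/\rho$, and let $\nu_*$ be the sum of the unit masses at their endpoints. It has moment zero, and $U_{\nu_*}(e^{i\theta})\ge c(\omega-|\theta|)_+$ by (A.3). Take $\nu_1=\nu_0+C'\nu_*$ and $\nu_2=\nu_1+\nu_*$. For large $C'$, (A.4) follows from (A.1) when $|\theta|\le\omega_1$, and from (A.2) otherwise.

*The case $2\beta\rho\le\pi$.* Here $a\ne0$. Since $\rho a=\lim_{s\searrow\rho}(s-\rho)\zeta_\Lambda(s)$, we have $|\arg a|\le\rho\omega_0$. Choose $\omega_0<\omega_1<\omega<\beta$. There are measures $\nu_1$ and $\nu_2$ with moment $a$, consisting of positive masses at $\pm\omega_1$ and at $\pm\omega$, respectively.

By (A.3), $(U_{\nu_2}-U_{\nu_1})(e^{i\theta})$ is a positive multiple of $\sin\rho(\omega-|\theta|)$ on each of the two intervals $\omega_1\le|\theta|\le\omega$. Between them it solves $u''+\rho^2u=0$ on an interval of length $<\pi/\rho$, so it stays positive. This is the second inequality in (A.4).

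For the first, note that $U_{\Lambda,r}-U_{\nu_1}$ is subharmonic for $|\arg v|<\omega_1$. Take $\rho<\rho'<\rho''<\pi/(2\omega_1)$ and subtract $\varepsilon\operatorname{Re}(v^{\rho''}+v^{-\rho''})$. By (A.1), the result is negative near $0$ and $\infty$, uniformly in $r$. By (A.2), it is negative on the boundary rays for large $r$. By the maximum principle it is then negative in the whole sector. Since $\varepsilon$ is arbitrary, this and (A.2) give (A.4). $\square$

## References

[A] S. Agmon, *On the eigenfunctions and on the eigenvalues of general elliptic boundary value problems*, Comm. Pure Appl. Math. 15 (1962), 119–147.

[AM] M. S. Agranovich and A. S. Markus, *On spectral properties of elliptic pseudo-differential operators far from self-adjoint ones*, Z. Anal. Anwend. 8 (1989), 237–260.

[BY] A. D. Baranov and D. V. Yakubovich, *One-dimensional perturbations of unbounded selfadjoint operators with empty spectrum*, arXiv:1304.5800.

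[C1] Y. Colin de Verdière, *Quasi-modes sur les variétés riemanniennes*, Invent. Math. 43 (1977), 15–52.

[C2] Y. Colin de Verdière, *Construction de laplaciens dont une partie finie du spectre est donnée*, Ann. Sci. École Norm. Sup. 20 (1987), 599–615.

[GG] A. Gaarde and G. Grubb, *Logarithms and sectorial projections for elliptic boundary problems*, arXiv:math/0703878.

[GK] I. C. Gohberg and M. G. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, Amer. Math. Soc., 1969.

[G1] G. Grubb, *Functional Calculus of Pseudodifferential Boundary Problems*, 2nd ed., Birkhäuser, 1996.

[G2] G. Grubb, *The sectorial projection defined from logarithms*, arXiv:1102.4051.

[GS] G. Grubb and R. T. Seeley, *Weakly parametric pseudodifferential operators and Atiyah–Patodi–Singer boundary problems*, Invent. Math. 121 (1995), 481–529.

[Ha] M. Hansmann, *Prescribed spectral configurations under rank-one perturbations*, arXiv:2610.33630.

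[H1] L. Hörmander, *The spectral function of an elliptic operator*, Acta Math. 121 (1968), 193–218.

[H2] L. Hörmander, *The Analysis of Linear Partial Differential Operators IV*, Springer, 1985.

[K] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966.

[L] B. Ya. Levin, *Distribution of Zeros of Entire Functions*, Amer. Math. Soc., 1964.

[P] R. Ponge, *Spectral asymmetry, zeta functions, and the noncommutative residue*, arXiv:math/0310102.

[S1] R. T. Seeley, *Complex powers of an elliptic operator*, Proc. Sympos. Pure Math. 10 (1967), 288–307.

[S2] R. T. Seeley, *The resolvent of an elliptic boundary problem*, and *Analytic extension of the trace associated with elliptic boundary problems*, Amer. J. Math. 91 (1969), 889–920 and 963–983.

[S3] R. T. Seeley, *A simple example of spectral pathology for differential operators*, Comm. Partial Differential Equations 11 (1986), 595–598.

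[Sj] J. Sjöstrand, *Spectral properties of non-self-adjoint operators*, arXiv:1002.4844.

[W] M. Wodzicki, *Local invariants of spectral asymmetry*, Invent. Math. 75 (1984), 143–177.
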